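# Critical inequalities and sharp regularity for complex Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le m<n$. We prove the Sobolev and isocapacitary inequalities for the complex $m$-Hessian operator in $\mathbb C^n$ at their critical exponents, and the weak-type endpoint of Błocki's integrability conjecture. We determine exactly which Sobolev spaces contain all $m$-subharmonic functions. We also find the optimal exponent in the Hölder estimate for the complex Hessian equation with $L^p$ right-hand side.

## 1. Introduction

Fix $2\le m<n$. Let $\sigma_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues of a Hermitian $n\times n$ matrix $A$. Put
$$\Gamma=\{A:\sigma_1(A)\ge0,\dots,\sigma_m(A)\ge0\},\qquad Hu=(u_{i\bar j}).$$
A subharmonic function $u\in L^1_{\rm loc}$ is *$m$-subharmonic* if $Hu$ takes values in $\Gamma$ in the sense of distributions.

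In the framework of Harvey and Lawson [HL1], this is the potential theory of a convex cone subequation whose edge functions are the classical pluriharmonic functions. The minimal subequation with the same edge defines the plurisubharmonic functions. We show that the regularity of the theory is decided by two singularities: the function $\log|z_1|$, which comes from the minimal subequation, and the Riesz kernel $-|z|^{-\gamma}$. Here and below
$$\gamma=\frac{2n}{m}-2,\qquad P=\frac{2n}{\gamma}=\frac{nm}{n-m},\qquad p^*=\frac{n(m+1)}{n-m}.$$

### Previous results

*Integrability.* Błocki [B] proved that $m$-subharmonic functions lie in $L^q_{\rm loc}$ for $q<n/(n-m)$, and conjectured this for $q<P$. After partial results in [DK, AC], the conjecture was recently proved by Pang, Sun, Wang and Zhou [PSWZ]. Their estimate does not reach the exponent $P$.

*Capacity and Sobolev inequalities.* Dinew and Kołodziej [DK] proved $|E|\le C\operatorname{cap}(E)^a$ for $a<n/(n-m)$. Sobolev inequalities were studied by Zhou [Z], and Åhag and Czyż [AC] proved them on $m$-hyperconvex domains for all exponents below $p^*$.

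For real Hessian equations the critical theory is due to Wang, Trudinger–Wang and Labutin [W, TW, La]. It rests on reduction to radial functions, comparison with the $p$-Laplacian, or Wolff potential estimates. These tools are not available in the complex case; see [CLi] on radial symmetry. For example, $\log|z_1|$ is an unbounded maximal function.

*Lelong numbers.* Harvey and Lawson [HL2] proved that the points where the $m$-Lelong number exceeds a given $t>0$ form a discrete set. Chu [Chu] gave a uniform bound on their number.

*Hölder continuity.* For $L^p$ densities, Nguyen [N] and Charabati [Ch] proved Hölder continuity with non-optimal exponents. For the Monge–Ampère equation on compact Kähler manifolds, the optimal threshold $\frac2n(1-\frac1p)$ was recently found in [MA].

### New results

Write $B_r=B(0,r)$ and $\mu=\operatorname{tr}Hu=\frac14\Delta u$. The $m$-Lelong number is
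$$\nu(x)=\lim_{r\to0}r^{2n/m}\mu(B(x,r))/|B_r|.$$
Unless stated otherwise, constants depend only on $n$, $m$ and the exponents involved.

**Theorem A.** *Let $u\le0$ be $m$-subharmonic in $B_{10}$, with $\int_{B_{10}}|u|\le1$.*

1. *For all $t>0$, $\;|\{u<-t\}\cap B_1|\le Ct^{-P}$.*
2. *If $1\le q<\infty$ and*
$$0\le s<\min\Big\{\frac2q,\ \frac{2n}q-\gamma\Big\},$$
*then $\|u\|_{W^{s,q}(B_1)}\le C$. For no other $s\geq 0$ does $W^{s,q}_{\rm loc}$ contain all $m$-subharmonic functions.*
3. *For all $t,\epsilon>0$, $\;\#\{x\in B_1:\nu(x)>t\}\le C_\epsilon t^{-m-\epsilon}$. The number $m$ cannot be lowered.*

The case $s=0$ of (2) is Błocki's conjecture, which we do not use. The case $s=1$ gives $\nabla u\in L^q_{\rm loc}$ for every $q<2$, exactly as for plurisubharmonic functions.

For bounded $m$-subharmonic $w$, let $\sigma_m(Hw)$ denote the Hessian measure, and put
$$\operatorname{cap}(E,\Omega)=\sup\Big\{\int_E\sigma_m(Hw): w\text{ is $m$-subharmonic in }\Omega,\ -1\le w\le0\Big\}.$$

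**Theorem B.** *There is $C=C(n,m)$ such that for every bounded open $\Omega\subset\mathbb C^n$ and every Borel set $E\subset\Omega$,*
$$|E|^{1-m/n}\le C\operatorname{cap}(E,\Omega).\tag{1.1}$$
*If $u$ is bounded and $m$-subharmonic in $\Omega$, and $u\to0$ at $\partial\Omega$, then*
$$\|u\|_{L^{p^*}(\Omega)}^{m+1}\le C\int_\Omega(-u)\,\sigma_m(Hu).\tag{1.2}$$
*If moreover $\sigma_m(Hu)=f\in L^1(\Omega)$, then*
$$u^*(\tau)\le C\int_\tau^{2|\Omega|}s^{\frac1n-1}f^{**}(s)^{\frac1m}\,ds\qquad(0<\tau<|\Omega|).\tag{1.3}$$

Here $u^*$ is the decreasing rearrangement of $|u|$, and $f^{**}(s)=\frac1s\int_0^sf^*$. Up to a constant, the right side of (1.3) is the radial solution with the rearranged density on a ball of volume $2|\Omega|$. Thus (1.3) is a substitute for Talenti's comparison theorem. It implies $\|u\|_\infty\le C|\Omega|^{\frac1n-\frac1{mp}}\|f\|_p^{1/m}$ for $p>n/m$, with no dependence on the diameter.

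Let $[u]_\alpha$ be the Hölder seminorm on $\overline\Omega$. Let $[u]_{\alpha,\partial}$ be the same supremum taken only over pairs with at least one point on $\partial\Omega$.

**Theorem C.** *Let $n/m<p<\infty$, and suppose*
$$0<\alpha\le2-\frac{2n}{mp},\qquad \alpha<\frac2m\Big(1-\frac1p\Big).$$
*Let $\Omega$ be a bounded domain. If $u$ is smooth and $m$-subharmonic in $\Omega$ and Lipschitz on $\overline\Omega$, then*
$$[u]_\alpha\le4[u]_{\alpha,\partial}+C\|\sigma_m(Hu)\|_{L^p(\Omega)}^{1/m},\tag{1.4}$$
*where $C$ also depends on $\operatorname{diam}\Omega$. No estimate of this form holds for*
$$\alpha>\min\Big\{2-\frac{2n}{mp},\ \frac2m\Big(1-\frac1p\Big)\Big\}.$$

*Consequently, let $\Omega$ be smooth and strictly pseudoconvex, and let $0\le f\in L^p(\Omega)$ be bounded near $\partial\Omega$. Then the continuous solution of $\sigma_m(Hu)=f$ with smooth boundary values lies in $C^\alpha(\overline\Omega)$ for every $\alpha$ in the range of (1.4).*

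We do not determine the best constants in Theorem B, nor whether (1.4) can hold at $\alpha=\frac2m(1-\frac1p)$.

### Method

Every proper face of $\Gamma$ other than a ray belongs to the minimal subequation. This gives a dichotomy at each point and scale: either the mass of $u$ grows essentially no faster than for a plurisubharmonic function, or the averaged Hessian lies well inside $\Gamma$ (§3).

The main step is to count the balls of the second kind with a bound independent of their radius (§§4–5). As in [DK, PSWZ], we compare with the solution of an auxiliary equation. A gradient estimate with the exact scaling of the Riesz kernel removes the dependence on the radius. Theorem C has a separate proof (§8).

## 2. Preliminaries

Write $A\succeq B$ if $A-B\in\Gamma$, and keep $\ge$ for the usual order on Hermitian matrices. Let $T_k(A)$ be the gradient of $\sigma_k$ at $A$, so that
$$\operatorname{tr}T_k(A)=(n-k+1)\sigma_{k-1}(A),\qquad \operatorname{tr}(T_k(A)A)=k\sigma_k(A).$$

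We use the following standard consequences of Gårding's theory [G, B]. The cone $\Gamma$ is convex and contains all $A\ge0$. For $A,B\in\Gamma$ and $1\le k\le m$,
$$\sigma_k(A+B)\ge\sigma_k(A),\qquad \operatorname{tr}(T_k(A)B)\ge0,\qquad T_k(A+B)\ge T_k(A)\ge0,$$
and $T_k>0$ on $\operatorname{Int}\Gamma$. By Maclaurin's inequalities, $(\sigma_k/\binom nk)^{1/k}$ is nonincreasing in $k\le m$ on $\Gamma$. In particular $\sigma_m=0$ on $\partial\Gamma$.

Since $\sigma_2\ge0$, we have $|A|\le\operatorname{tr}A$ on $\Gamma$. So $\Gamma$ contains no line, and $Hu$ is a measure dominated by $\mu$.

For $A\in\Gamma$ put $\ell(A)=\max\{t:A\succeq tI\}$. This is Harvey and Lawson's canonical operator, and it is monotone for $\succeq$. The inequality $\operatorname{tr}\big(T_k(A)(A-\ell(A)I)\big)\ge0$ gives
$$\ell(A)\sigma_{k-1}(A)\le m\,\sigma_k(A)\qquad(1\le k\le m).\tag{2.1}$$

For smooth $m$-subharmonic $u$, the tensor $T_k(Hu)$ is divergence free. Integrating by parts twice gives
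$$\int\chi\,\sigma_k(Hu)\le C\int|u|\,|H\chi|\,\sigma_{k-1}(Hu)\qquad(\chi\in C^2_c).\tag{2.2}$$
Iteration gives the Chern–Levine–Nirenberg inequality $\int_K\sigma_k(Hu)\le C_{K,O}\sup_O|u|^k$ for $K\Subset O$. For two such functions,
$$\sigma_m(Hv)-\sigma_m(Hu)=\operatorname{tr}\big(\overline T\,H(v-u)\big),\qquad \overline T=\int_0^1T_m\big(tHv+(1-t)Hu\big)\,dt,\tag{2.3}$$
and $\overline T$ is divergence free.

We also use the classical solvability theorem [Li, CKNS]. On a smooth bounded strictly pseudoconvex domain, the equation $\sigma_k(Hv)=F$, $k\le n$, with smooth positive $F$ and smooth boundary values has a $k$-subharmonic solution that is smooth up to the boundary.

### Averages

Let $M_ru(x)$ be the mean of $u$ over $B(x,r)$. Put
$$H_ru(x)=\frac{Hu(B(x,r))}{|B_r|},\qquad a_r(x)=r^2\operatorname{tr}H_ru(x).$$
For smooth $u$ we have $H_ru=H(M_ru)$, and
$$r^\gamma a_r\ \text{ is nondecreasing in } r,\qquad 0\le r\,\partial_rM_ru\le Ca_r.\tag{2.4}$$

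To see this, let $g(|z|^2)$ be the average of $u(x+\cdot)$ over $U(n)$. It is $m$-subharmonic, and $a_r=nr^2g'(r^2)$. Its $\sigma_m$ is a positive multiple of $t^{1-n}(t^ng'(t)^m)'$ at $t=|z|^2$, which proves the first assertion. The second follows because $r\partial_rM_ru$ is the mean over $y\in B_1$ of $\frac2na_{r|y|}\le\frac2n|y|^{-\gamma}a_r$.

In particular, if $\int_{B_8}|u|\le1$, then $\mu(B_7)\le C$ and
$$a_r+|M_ru|\le Cr^{-\gamma}\quad\text{on }B_6,\qquad0<r\le1.\tag{2.5}$$

## 3. The dichotomy

The first lemma is a case of Renegar's description of the faces of derivative cones [R]. We include a proof.

**Lemma 1.** *Let $\mathcal C\subset\Gamma$ be a convex cone on which $\sigma_m=0$. Then either all elements of $\mathcal C$ are positive semidefinite, or $\mathcal C$ is a ray spanned by a matrix of rank at least $2$.*

*Proof.* First suppose that $D\in\Gamma$ and $\sigma_{m-1}(D)=\sigma_m(D)=0$. The polynomial $\det(tI+D)$ has only real roots, and its $(n-m)$-th derivative has a multiple root at $0$. A multiple root of the derivative of a real-rooted polynomial is a root of that polynomial. Hence $\sigma_j(D)=0$ for all $j\ge m-1$. All coefficients are therefore nonnegative, so there is no positive root, and $D\ge0$.

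Now let $A,B\in\mathcal C$ span a plane $\Pi$. The polynomial $\sigma_m$ vanishes on an open subset of $\Pi$, hence on $\Pi$. The sector $\Pi\cap\Gamma$ contains no line, so it is spanned by its two boundary rays. On these rays $\sigma_{m-1}=0$. Otherwise $\sigma_1,\dots,\sigma_{m-1}$ would be positive nearby, and a neighbourhood in $\Pi$ would lie in $\Gamma$. By the first paragraph, $A,B\ge0$.

It remains to note that an element of $\Gamma$ of rank at most one is semidefinite. ∎

**Lemma 2.** *For each $\theta\in(0,1)$ there is $C_\theta$ such that every smooth $m$-subharmonic function near $\overline{B(x,r)}$ satisfies*
$$a_{\theta r}(x)\le\max\big\{2a_r(x),\ C_\theta\,r^2\ell(H_ru(x))\big\}.$$

*Proof.* Since $a_{\theta r}\le\theta^{-\gamma}a_r$, it suffices to show that $a_{\theta r}>2a_r$ implies $\ell(H_ru)\ge c_\theta\operatorname{tr}H_ru$.

Suppose this fails. After rescaling, there are functions $u_j$ on $B_1$ with
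$$\mu_j(B_1)=1,\qquad\mu_j(B_\theta)>2\theta^{2n-2},\qquad\ell(Hu_j(B_1))\to0.$$
A subsequence of the measures $Hu_j|_{B_1}$ converges weakly on $\overline B_1$ to a $\Gamma$-valued measure $\Theta$. Its trace $\mu$ is a probability measure with $\mu(\overline B_\theta)\ge2\theta^{2n-2}$. In $B_1$, $\Theta$ is a closed $(1,1)$-current. The matrix $A=\Theta(\overline B_1)$ lies on $\partial\Gamma$.

The matrices $\int\varphi\,d\Theta$, with $\varphi\ge0$ bounded and Borel, form a convex cone in $\Gamma$. On this cone $\sigma_m=0$, because $\int\varphi\,d\Theta\preceq(\sup\varphi) A$. By Lemma 1 there are two cases.

If $\Theta\ge0$, Lelong's monotonicity formula for closed positive currents gives $\mu(\overline B_\theta)\le\theta^{2n-2}$.

Otherwise $\Theta=A\mu$ and $A$ has rank at least $2$. Diagonalize $A$. Closedness gives $A_{i\bar i}\,\partial_k\mu=0$ whenever $k\ne i$. Hence $\mu$ has constant density in $B_1$, and $\mu(\overline B_\theta)\le\theta^{2n}$.

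Both conclusions contradict $\mu(\overline B_\theta)\ge2\theta^{2n-2}$. ∎

It is essential that the factor $2$ does not depend on $\theta$.

## 4. The Hessian mass of an average

**Proposition 3.** *Let $u$ be smooth and $m$-subharmonic in $B_8$. For $\epsilon>0$ and $0<r\le1$,*
$$\int_{B_5}\sigma_m(H_ru)\le C_\epsilon r^{-\epsilon}\|u\|_{L^1(B_8)}^m.$$

*Proof.* Normalize $\|u\|_{L^1(B_8)}=1$. Choose $\theta$ with $\theta^{-\epsilon}\ge8^n$; constants may depend on $\theta$. Put $r_j=\theta^j$, and choose $J$ with $r_{J+1}<r\le r_J$. On $B_6$ define
$$U=\sum_{j=0}^JM_{r_j}u.$$

Let $0<\rho\le1$ and $j\le J$. If $r_j>\theta\rho$, then $a_{r_j}\le C\rho^{-\gamma}$ by (2.5). Otherwise $j\ge1$ and $r_{j-1}\le\rho$, so Lemma 2 gives
$$a_{r_j}\le2a_{r_{j-1}}+C\rho^2\ell(HU).$$
By induction, $a_{r_j}\le C2^j(\rho^{-\gamma}+\rho^2\ell(HU))$. By (2.4), $|M_{r_j}u|\le C+C\sum_{i<j}a_{r_i}$. Therefore, at every point of $B_6$ and for every $\rho\in(0,1]$,
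$$|U|\le D\big(\rho^{-\gamma}+\rho^2\ell(HU)\big),\qquad D=C\,8^J\geq1.\tag{4.1}$$

Fix $\chi\in C_c^\infty(B_6)$ with $0\le\chi\le1$ and $\chi=1$ on $B_5$. For $0\le k\le m$ put
$$X_k=\int_{\{\chi>0\}}\chi^{k(2+\gamma)}\sigma_k(HU).$$
For $k\ge1$, (2.2) gives
$$X_k\le C\int\chi^{k(2+\gamma)-2}\,|U|\,\sigma_{k-1}(HU).$$
At each point with $\chi(x)>0$, apply (4.1) with $\rho=cD^{-1/2}\chi(x)$, where $c$ is a small constant. Using (2.1), we get
$$X_k\le CD^{1+\gamma/2}X_{k-1}+\tfrac12X_k.$$
Since $m(1+\gamma/2)=n$, it follows that $X_m\le CD^n\le Cr^{-\epsilon}$. Finally, $H_ru\preceq\theta^{-2n}H_{r_J}u\preceq\theta^{-2n}HU$. ∎

## 5. A count independent of the scale

We now replace the loss $r^{-\epsilon}$ by a small power of the number of balls being counted. The tool is a refined Kato inequality, analogous to the classical one for harmonic functions. Put
$$d=\frac2\gamma=\frac m{n-m}.$$

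**Lemma 4.** *Let $A=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\in\operatorname{Int}\Gamma$. Write $T_m(A)=\operatorname{diag}(\kappa_1,\dots,\kappa_n)$ and $S=\sum_j\kappa_j\lambda_j^2$. For every $i$ and every $t\ge0$,*
$$\kappa_i(t+\lambda_i)^2+S\ge\frac{1+d}{2+d}\,\kappa_it^2.$$

*Proof.* This is clear if $\lambda_i\ge0$, so let $x=-\lambda_i>0$. Let $s_k$ be the elementary symmetric functions of the other $n-1$ eigenvalues. Then $s_1,\dots,s_{m-1}>0$ and $\kappa_i=s_{m-1}$. Put $y=s_m/s_{m-1}$. Since $\sigma_m(A)=\kappa_i(y-x)$, we have $y>x$.

The Newton inequalities in $n-1$ variables give
$$s_1\ge\frac{m(n-1)}{n-m}\,y\ge my,\qquad(m+1)s_{m+1}\le(m-d)\kappa_iy^2.$$
Now use $S=\sigma_1\sigma_m-(m+1)\sigma_{m+1}$ and $\sigma_{m+1}=s_{m+1}-xs_m$:
$$\frac S{\kappa_i}\ge(my-x)(y-x)+(m+1)xy-(m-d)y^2=x^2+dy^2\ge(1+d)x^2.$$
Finally, $(t-x)^2+(1+d)x^2\ge\frac{1+d}{2+d}t^2$. ∎

**Lemma 5.** *Let $v\le0$ be smooth and $m$-subharmonic, with $\sigma_m(Hv)=1$ on an open set. Then*
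$$Q=\frac{|\nabla v|}{(1-v)^{1+1/\gamma}}$$
*has no positive local maximum in that set.*

*Proof.* Suppose it has one. Put $w=\sum_k|v_k|^2$. For some $K>0$, and with $W(v)=K(1-v)^{2+d}$, the function $w-W(v)$ has a local maximum equal to $0$ at that point. Diagonalize $Hv$ there, and put $t=-W'(v)>0$.

The first derivatives of $w-W(v)$ vanish, so $\sum_kv_{ki}v_{\bar k}=-(t+\lambda_i)v_i$. Hence
$$\sum_k|v_{ki}|^2\ge(t+\lambda_i)^2\frac{|v_i|^2}w.$$
Let $L=\operatorname{tr}(T_m(Hv)H\,\cdot\,)$. Differentiating the equation gives $Lv_k=0$. By Lemma 4,
$$
\begin{aligned}
Lw=\sum_{i,k}\kappa_i|v_{ki}|^2+S&\ge\sum_i\frac{|v_i|^2}w\big(\kappa_i(t+\lambda_i)^2+S\big)\\
&\ge\frac{1+d}{2+d}\,\frac{(W')^2}W\sum_i\kappa_i|v_i|^2=W''\sum_i\kappa_i|v_i|^2.
\end{aligned}
$$
On the other hand, $L(W(v))=W''\sum_i\kappa_i|v_i|^2-mt$. Thus $L(w-W(v))\ge mt>0$ at a maximum, a contradiction. ∎

**Proposition 6.** *Let $u\le0$ be smooth and $m$-subharmonic near $\overline B_8$, with $\int_{B_8}|u|\le1$. Let $0<r\le1$ and $t>0$. Suppose that*
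$$Hu\succeq t\,r^{-2n/m}I$$
*on $N$ disjoint balls $D_j=B(x_j,r)\subset B_2$. Then $N\le C_\epsilon t^{-m-\epsilon}$ for every $\epsilon>0$, with $C_\epsilon$ independent of $r$.*

*Proof.* We may assume $N\ge1$, and then $t\le C$ by (2.5). Fix a nonzero $\varphi\in C_c^\infty(B_1)$ with $0\le\varphi\le1$. Let $v\le0$ be the smooth solution of
$$\sigma_m(Hv)=F:=\Big(1+r^{-2n/m}\sum_j\varphi\big(\tfrac{z-x_j}r\big)\Big)^m\ \text{ in }B_8,\qquad v=0\ \text{ on }\partial B_8.$$
The function $u/t+|z|^2-64$ is a subsolution, so it lies below $v$. Thus
$$\|v\|_{L^1(B_8)}\le C/t,\qquad\int_{B_2}F\ge cN.\tag{5.1}$$

*Step 1: barriers.* The Hessian of $-(1+|z|^2)^{-\gamma/2}$ has eigenvalues proportional to $\big(1,\dots,1,1-\frac nm\frac{|z|^2}{1+|z|^2}\big)$, so it lies in $\operatorname{Int}\Gamma$. By scaling, for a suitable $C_1$ the function
$$G=|z|^2-64-C_1\sum_j(r^2+|z-x_j|^2)^{-\gamma/2}$$
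satisfies $HG\succeq I$ everywhere and $HG\succeq(1+r^{-2n/m})I$ on each $D_j$. Hence $G\le v$, and
$$|v|\le CN\quad\text{on }B_8\setminus B_3.\tag{5.2}$$
Comparison with $CN(|z|^2-64)$ on this annulus gives $|\nabla v|\le CN$ on $\partial B_8$.

*Step 2: a gradient bound depending on $r$.* Let $L=\operatorname{tr}(T_m(Hv)H\,\cdot\,)$. We have $LG\ge0$. On each $D_j$, Maclaurin's inequality gives
$$LG\ge r^{-2n/m}\operatorname{tr}T_m(Hv)\ge c\,r^{-2n/m}F^{1-1/m}.$$
Therefore $|\nabla F|\le Cr^{-1}LG$ everywhere. For a real unit vector $e$ we have $L(\partial_ev)=\partial_eF$. The maximum principle applied to $\partial_ev+Cr^{-1}G$ gives
$$|\nabla v|\le CN+Cr^{-1}\sup|G|\le CNr^{-\gamma-1}.$$

*Step 3: a gradient bound independent of $r$.* We have $\Delta v\ge cF^{1/m}$. The Green function of the Laplacian in $B_8$ is at least $c|z-y|^{2-2n}$ for $z,y\in\overline B_2$. Hence $-v\ge cr^{-\gamma}$ on each $\overline D_j$.

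By Steps 1 and 2, the function $Q$ of Lemma 5 is at most $CN$ on $\partial B_8\cup\bigcup_j\overline D_j$. Elsewhere $F=1$, so Lemma 5 gives $Q\le CN$ throughout $B_8$. With (5.2), this yields
$$|\nabla v|\le CN^{2+1/\gamma}\quad\text{on }B_8\setminus B_3.\tag{5.3}$$

*Step 4: the mass.* Fix $\chi\in C_c^\infty(B_5)$ with $0\le\chi\le1$ and $\chi=1$ on $B_4$. Put $\rho=\frac12N^{-m-1-1/\gamma}$. Apply (2.3) to $v$ and $M_\rho v$, and integrate by parts twice:
$$\Big|\int\chi\big(F-\sigma_m(H_\rho v)\big)\Big|\le C\int_{B_5\setminus B_4}|v-M_\rho v|\,\sigma_{m-1}(Hv+H_\rho v).$$
By (5.3), (5.2) and the Chern–Levine–Nirenberg inequality, the right side is at most $C\rho N^{2+1/\gamma}N^{m-1}\le C$.

Proposition 3 and (5.1) now give, for every $\epsilon'>0$,
$$N\le C+C\rho^{-\epsilon'}t^{-m}\le CN^{(m+1+1/\gamma)\epsilon'}t^{-m}.$$
Choose $\epsilon'$ so that the exponent of $N$ on the right is $\epsilon/(m+\epsilon)$. ∎

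## 6. Proof of Theorem A

We first assume that $u\le0$ is smooth near $\overline B_9$, with $\int_{B_9}|u|\le1$. Put $b_r=r^{2n/m}\ell(H_ru)$. By (2.5), $b_r\le C$ on $B_2$.

Let $r\le\frac12$. Suppose that $x_1,\dots,x_N\in B_{3/2}$ are $2r$-separated and that $b_r(x_j)>t$. On $B(x_j,r)$ we have $H_{2r}u\succeq4^{-n}H_ru(x_j)$. Proposition 6, applied to $M_{2r}u$, gives
$$N\le C_\epsilon t^{-m-\epsilon}.\tag{6.1}$$
Taking a maximal separated set, we get $|\{b_r>t\}\cap B_{3/2}|\le C_\epsilon r^{2n}t^{-m-\epsilon}$. Since $b_r$ is bounded,
$$\int_{B_{3/2}}b_r^q\le Cr^{2n}\qquad(q>m).\tag{6.2}$$

Put $q_0=(2n-2)/\gamma$, and note that $m<q_0<P$.

**Proposition 7.** *For $0<r\le1$ and $\epsilon>0$,*
$$\int_{B_1}a_r^q\le Cr^{2n-\gamma q}\quad(q>q_0),\qquad\int_{B_1}a_r^q\le C_\epsilon r^{2-\epsilon}\quad(1\le q\le q_0).$$

*Proof.* Let $q>q_0$ and $\theta,r\le\frac18$. Put $I(r)=\int_{B_{1+4r}}a_r^q$. By Lemma 2,
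$$a_{\theta r}^q\le2^{q-1}a_{\theta r}a_r^{q-1}+C_\theta^q\, r^{-\gamma q}b_r^q.$$

Tile $\mathbb C^n$ by cubes of diameter $r/2$. For a cube $K$, let $K^*$ be its $r$-neighbourhood. Then $\int_Ka_{\theta r}\le\theta^2r^2\mu(K^*)$ and $\sup_Ka_r\le Cr^{2-2n}\mu(K^*)$. Hence
$$\int_Ka_{\theta r}a_r^{q-1}\le C\theta^2r^{2n}\big(r^{2-2n}\mu(K^*)\big)^q\le C\theta^2\sum_{K'\cap K^*\ne\emptyset}\int_{K'}a_r^q.$$
The last step uses that the sum has boundedly many terms and that $r^{2-2n}\mu(K')\le Ca_r$ on each cube $K'$.

Sum over the cubes $K$ meeting $B_{1+4\theta r}$. All the cubes $K'$ that occur lie in $B_{1+4r}$. With (6.2) we obtain
$$I(\theta r)\le C_0\theta^2I(r)+C'_\theta r^{2n-\gamma q},$$
where $C_0$ does not depend on $\theta$.

Since $2n-\gamma q<2$, we can fix $\theta$ with $C_0\theta^2\le\frac12\theta^{2n-\gamma q}$. Then $I(r)/r^{2n-\gamma q}$ is bounded along $r=\theta^j$, $j\ge1$. The other radii follow from (2.4) and (2.5).

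For $1\le q\le q_0$, choose $q_1>q_0$ with $2n-\gamma q_1=2-\epsilon$. Then use $a_r^q\le a_r+a_r^{q_1}$ and $\int_{B_1}a_r\le Cr^2$. ∎

**Proof of (1).** Fix $q\in(q_0,P)$. By (2.4) and Proposition 7,
$$\|M_ru-u\|_{L^q(B_1)}\le C\int_0^r\|a_\rho\|_{L^q(B_1)}\frac{d\rho}\rho\le Cr^{2n/q-\gamma}.$$
Also $|M_ru|\le C_2r^{-\gamma}$ by (2.5). For $t\ge2C_2$, define $r$ by $t=2C_2r^{-\gamma}$. Chebyshev's inequality gives
$$|\{u<-t\}\cap B_1|\le Ct^{-q}r^{2n-\gamma q}\le Ct^{-P}.$$
Smaller $t$ are trivial. A general $u$ is the decreasing limit of its mollifications, so the estimate passes to the limit.

**Proof of (2).** By mollification and Fatou's lemma, Proposition 7 holds for general $u$. Let $\varphi$ be a radial mollifier supported in $B_1$, and let $\varphi_r$ denote its $L^1$-normalized dilates.

The function $\varphi-\varphi_{1/2}$ is radial with integral zero, so it equals $\Delta k$ for some $k\in C_c^\infty(B_1)$. Thus
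$$w_r:=u*\varphi_r-u*\varphi_{r/2}=r^2k_r*\Delta u,$$
and $|\nabla^iw_r|\le Cr^{-i}a_r$ for $i=0,1,2$. By interpolation,
$$\|w_r\|_{W^{s,q}(B_1)}\le Cr^{-s}\|a_r\|_{L^q(B_1)}.$$
In the stated range of $s$, Proposition 7 shows that this is summable over $r=2^{-j}$. Since $u=u*\varphi-\sum_{j\ge0}w_{2^{-j}}$, the bound follows.

For sharpness, note that $|z|^{-\gamma}\notin L^P_{\rm loc}$. For $q<P$ we have $\log|z_1|\notin W^{2/q,q}_{\rm loc}$ and $|z|^{-\gamma}\notin W^{2n/q-\gamma,q}_{\rm loc}$. Indeed, by scaling, each dyadic shell around the singular set contributes at least a fixed positive amount to the $q$-th power of the top-order seminorm.

**Proof of (3).** Fix $\theta$ with $\theta^{-\gamma}>2$. Let $x_1,\dots,x_N\in B_1$ be distinct points with $\nu(x_j)>t$. Since $r^\gamma a_r(x_j)\to\nu(x_j)$, for small $r$ these points are $2r$-separated and
$$a_{\theta r}(x_j)>2a_r(x_j)>2tr^{-\gamma}.$$
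Choose such an $r$ for which $\mu$ does not charge the spheres involved. The inequalities then persist for a fine mollification of $u$. For that mollification Lemma 2 gives $b_r(x_j)>ct$, and (6.1) applies.

For sharpness, let $g=-\chi|z|^{-\gamma}$, where $0\le\chi\in C_c^\infty(B_{1/2})$ equals $1$ near $0$. Then $Hg\succeq-CI$. For a small fixed $c>0$, the functions
$$|z|^2-100+ch^2\sum_{x\in h\mathbb Z^{2n}\cap B_1}g\Big(\frac{z-x}h\Big),\qquad 0<h<1,$$
are $m$-subharmonic and bounded in $L^1(B_{10})$. Each has about $h^{-2n}$ points with Lelong number comparable to $h^{2n/m}$. ∎

## 7. Proof of Theorem B

We use two standard facts of Hessian potential theory; see [DK, Lu].

**(a)** If $K$ is a compact subset of a ball $B$, its regularized relative extremal function $u_K$ is $m$-subharmonic, with $-1\le u_K\le0$. It tends to $0$ at $\partial B$, equals $-1$ almost everywhere on $K$, and has total Hessian mass $\operatorname{cap}(K,B)$.

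**(b)** If $u$ is bounded and $m$-subharmonic in $\Omega$ and tends to $0$ at $\partial\Omega$, the comparison principle gives
$$t^m\operatorname{cap}(\{u<-s-t\},\Omega)\le\int_{\{u<-s\}}\sigma_m(Hu)\qquad(s\ge0,\ t>0).$$

**Proof of (1.1).** The two sides scale in the same way, so assume $\Omega\subset B_1$. Let $K\subset E$ be compact, and put
$$M=\operatorname{cap}(K,B_{10})\le\operatorname{cap}(E,\Omega).$$
Testing the capacity with $|z|^2/100-1$ shows that $|E'|\le C\operatorname{cap}(E',B_{10})$ for every Borel set $E'\subset B_{10}$. By (a) and (b), $|\{u_K<-t\}|\le CMt^{-m}$. Since $m>1$, this gives $\|u_K\|_{L^1(B_{10})}\le CM^{1/m}$.

Theorem A(1) now yields
$$|K|\le|\{u_K<-\tfrac12\}\cap B_1|\le CM^{P/m}=CM^{n/(n-m)}.$$
Take the supremum over $K$.

**Proof of (1.2).** Put $V(t)=|\{u<-t\}|$ and $\mathcal E=\int(-u)\sigma_m(Hu)$. By (1.1) and (b),
$$t^mV(s+t)^{1-m/n}\le C\int_{\{u<-s\}}\sigma_m(Hu).\tag{7.1}$$
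Set $s=t$ and integrate, to obtain
$$\int_0^\infty t^mV(t)^{1-m/n}\,dt\le C\mathcal E.$$
Since $V$ is nonincreasing, this implies $t^{p^*}V(t)\le C\mathcal E^{n/(n-m)}$. Therefore
$$\int_0^\infty t^{p^*-1}V\,dt=\int_0^\infty(t^{p^*}V)^{m/n}\,t^mV^{1-m/n}\,dt\le C\mathcal E^{n/(n-m)},$$
which is (1.2).

**Proof of (1.3).** We may assume $f\not\equiv0$. Put
$$V_k=2^{-k}|\Omega|,\qquad t_k=C_3V_k^{1/n}f^{**}(V_k)^{1/m}.$$
If $V(s)\le V_k$, the integral in (7.1) is at most $V_kf^{**}(V_k)$. For $C_3$ large, this gives $V(s+t_k)\le V_{k+1}$. Hence $u^*(\tau)\le\sum_{i<k}t_i$ when $V_k\le\tau<V_{k-1}$. Finally, $sf^{**}(s)$ is nondecreasing, so
$$t_i\le C\int_{V_i}^{2V_i}s^{\frac1n-1}f^{**}(s)^{\frac1m}\,ds.$$
Summing over $i<k$ proves (1.3). ∎

## 8. Proof of Theorem C

We use Kołodziej's estimate [K] in its scaled form. If $\psi$ is smooth and plurisubharmonic on a closed ball of radius $R$ and vanishes on the boundary, then for every $q>1$,
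$$\|\psi\|_\infty\le C_qR^{2-2/q}\|\det H\psi\|_{q}^{1/n}.\tag{8.1}$$
As in the classical argument of Walsh and Bedford–Taylor, we compare $u$ with a translate.

### The estimate

Write $f=\sigma_m(Hu)$. We may assume $A:=[u]_\alpha>4[u]_{\alpha,\partial}$. Since $\alpha<1$ and $u$ is Lipschitz, the seminorm is attained at two interior points, at some distance $\delta>0$.

Replace $u$ by $u(\delta z)/(A\delta^\alpha)$, keeping the names $u$ and $\Omega$. The new domain has diameter $R_0\le C/\delta$, and the new density has $L^p$ norm
$$\mathcal F=A^{-m}\delta^{2m-m\alpha-2n/p}\|f\|_p.$$
Now $[u]_\alpha=1$, and $u(x_0+h)-u(x_0)=1$ for some $x_0$ and some unit vector $h$.

Put $g=u(\cdot+h)-u$ on $\Omega'=\Omega\cap(\Omega-h)$. Then $g\le1$, $[g]_\alpha\le2$, and $g\le\frac14$ on $\partial\Omega'$. For $\frac12\le s\le\frac34$, let $E_s\Subset\Omega'$ be the component of $\{g>s\}$ containing $x_0$, and put $V(s)=|E_s|$. The Hölder bound on $g$ gives $V(s)\ge c$.

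Fix $\frac12\le s<s+3\tau\le\frac34$. Write $E=E_{s+\tau}$ and $V=V(s)$.

*Step 1: an energy inequality.* Let $\phi$ be smooth and plurisubharmonic near $\overline E$. Suppose that $-1\le\phi\le0$ and $T_m(H\phi)\ge\Lambda I$ on $E$. We claim that
$$\tau^{m+1}\Lambda\,V(s+3\tau)\le C\mathcal F\,V^{1-1/p}.\tag{8.2}$$

Put $v=u(\cdot+h)+\tau\phi$. Let $w=(v-u-s-\tau)_+$ on $E$, extended by zero. This function is Lipschitz, $0\le w\le1$, and $w\ge\tau$ on $E_{s+3\tau}$. In (2.3) we have $\overline T\ge\frac1m\tau^{m-1}\Lambda I$ on $E$. Integration by parts gives
$$c\,\tau^{m-1}\Lambda\int|\nabla w|^2\le\int w\big(\sigma_m(Hu)-\sigma_m(Hv)\big)\le\mathcal F\,V^{1-1/p}.$$

Fix an integer $k$ with $k/2>k^\alpha$. For any $x$, the points $x,x+h,\dots,x+(k-1)h$ cannot all lie in $E$, since this would give $u(x+kh)-u(x)>k/2$. Hence $w$ vanishes at one of them, and
$$w(x)\le\int_0^k|\nabla w(x+th)|\,dt.$$
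Thus $\|w\|_2\le k\|\nabla w\|_2$, and (8.2) follows.

*Step 2: two choices of $\phi$.* The function $\phi=|z-x_0|^2/R_0^2-1$ allows
$$\Lambda_0=R_0^{-2(m-1)}.$$
We show that, for every $\epsilon>0$, another choice allows
$$\Lambda_1=c\,\tau^{C}\,V^{-\frac{m-1}{n-1}-\epsilon}.$$

Put $\rho=(\tau/2)^{1/\alpha}$. The $\rho$-neighbourhood of $E$ lies in $E_s$. Since $E$ is connected, counting disjoint balls of radius $\rho$ centred in $E$ shows that $E\subset B(x_0,R)$ with $R=C\rho^{1-2n}V\ge1$.

On $\overline{B(x_0,2R)}$ choose a smooth function $0<F\le1$ that equals $1$ on the $\rho/2$-neighbourhood of $E$ and has $\int F\le2V$. Let $\psi$ solve $\det H\psi=F$ with zero boundary values. By (8.1) with $q$ close to $1$, we have $\|\psi\|_\infty^n\le CR^\epsilon V$.

Take $\phi=M_{\rho/2}\psi/\|\psi\|_\infty$. On $E$ we have $-1\le\phi\le0$ and $0\le H\phi\le C\rho^{-2}I$. Concavity of $\det^{1/n}$ gives $\det H\phi\ge cR^{-\epsilon}/V$ there. So any $n-1$ eigenvalues of $H\phi$ have product at least $c\rho^2R^{-\epsilon}/V$. By Maclaurin's inequality in $n-1$ variables,
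$$T_m(H\phi)\ge c\big(\rho^2R^{-\epsilon}/V\big)^{\frac{m-1}{n-1}}I\ge\Lambda_1I.$$

*Step 3: iteration.* Put
$$\vartheta=\max\Big\{0,\ \frac{m\alpha-2+2n/p}{2(m-1)}\Big\}.$$
The two hypotheses on $\alpha$ give $\vartheta\le1$ and $\vartheta\frac{m-1}{n-1}<\frac1p$. Choose $\epsilon$ so small that
$$\eta=\frac1p-\vartheta\Big(\frac{m-1}{n-1}+\epsilon\Big)>0.$$
Since (8.2) holds for $\Lambda_0$ and for $\Lambda_1$, it holds for $\Lambda_0^{1-\vartheta}\Lambda_1^\vartheta$. Thus, for $\frac12\le s<s'\le\frac34$,
$$V(s')\le C(s'-s)^{-C}\,Y\,V(s)^{1-\eta},\qquad Y=\mathcal FR_0^{2(m-1)(1-\vartheta)}.$$
With $s_j=\frac12+2^{-j-2}$, this reads $V(s_j)\le C2^{Cj}YV(s_{j+1})^{1-\eta}$. Since $V(\frac12)<\infty$, iteration gives
$$c\le V(\tfrac34)\le CY^{1/\eta}.$$
Therefore
$$A^m\le C\delta^{\,2-m\alpha-2n/p+2(m-1)\vartheta}\|f\|_p.$$
The exponent of $\delta$ is nonnegative, and $\delta$ is at most the original diameter. This proves (1.4).

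### Weak solutions

Approximate $f$ in $L^p$ by smooth positive functions $f_j$ that are uniformly bounded in a fixed neighbourhood of $\partial\Omega$. By the stability theorem of [DK], the corresponding smooth solutions $u_j$ converge uniformly to $u$.

Let $u_0$ be the harmonic extension of the boundary values, and let $\varrho$ be a strictly plurisubharmonic defining function. For a large $K$ independent of $j$,
$$u_0+K\varrho\le u_j\le u_0.$$
The lower bound follows away from the boundary from the uniform bound on $u_j$, and then near the boundary by comparison. So $[u_j]_{\alpha,\partial}$ is bounded, and (1.4) gives a uniform bound on $[u_j]_\alpha$. Hence $u\in C^\alpha(\overline\Omega)$.

### Sharpness

Let $\Omega=B_1$, and let $0\le\chi\in C_c^\infty(B_{1/2})$ equal $1$ near $0$. For small $a>0$ put
$$u=\chi^2\zeta^a+C(|z|^2-1),\qquad\zeta=(|z|^2+\delta^2)^{1/2}\quad\text{or}\quad\zeta=(|z_1|^2+\delta^2)^{1/2}.$$
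Since $\log\zeta$ is plurisubharmonic, $H(\chi^2\zeta^a)\ge2\chi^2\zeta^aH\log\chi\ge-CI$ where $\chi>0$. Where $\chi=0$, the function $\chi^2\zeta^a$ has a minimum, so its Hessian is nonnegative. Thus $u$ is plurisubharmonic for some $C$ independent of $\delta$. As $\delta\to0$, $[u]_{\alpha,\partial}$ stays bounded, while $[u]_\alpha\ge c\delta^{a-\alpha}$.

In the first case $\sigma_m(Hu)\le C\zeta^{m(a-2)}$, so
$$\|\sigma_m(Hu)\|_p^{1/m}\le C\delta^{a-2+2n/(mp)}.$$
An estimate of the form (1.4) therefore forces $\alpha\le2-\frac{2n}{mp}$.

In the second case $u_{1\bar1}=O(\zeta^{a-2})$. The other entries in the first row and column are $O(\zeta^{a-1})$, and the remaining entries are bounded. Hence $\sigma_m(Hu)\le C\zeta^{a-2}$, and
$$\|\sigma_m(Hu)\|_p^{1/m}\le C\delta^{(a-2+2/p)/m}.$$
Letting $\delta\to0$ and then $a\to0$ forces $\alpha\le\frac2m(1-\frac1p)$. ∎
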